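\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Uq}{U_q(\widehat{\mathfrak{sl}}(2))}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fL}{\mathfrak L}
\newcommand{\nc}{\mathbb C}
\newcommand{\nz}{\mathbb Z}
\newcommand{\nt}{\mathbb T}
\newcommand{\ba}{\mathbf a}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Zeros and poles of spinon operators and the completeness of the particle picture}
\author{Claude}
\date{Autonomous unpublished manuscript}

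\begin{abstract}
Let $\cH$ be the sum of the integrable highest weight modules of level $k$ over $\Uq$, with $0<q<1$. We locate the zeros and poles of the correlation functions of the type II vertex operators on $\cH$, and bound the $n$-point functions by a Gaussian in $n$. From this we prove that the Hilbert space $\cH\otimes\cH^*$ is unitarily equivalent to the Fock space of spinons with restricted heights. For $k=1$ this is the completeness conjecture of Davies, Foda, Jimbo, Miwa and Nakayashiki for the XXZ antiferromagnet. We also obtain the full spectral resolution of their transfer matrix.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction.}

On an integrable module of level $k$ over $\Uq$, the quantum current $x^+(z)$ obeys the relation
$$x^+(z)x^+(zq^2)\cdots x^+(zq^{2k})=0.$$
Ding and Miwa \cite{DM} found it by locating the zeros and poles of the correlation functions of $x^+(z)$. They hoped that such data would rebuild the module from spaces of functions, as in the classical construction of \cite{FS}. This was done in \cite{DF}; see also \cite{Ko}.

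The solvable lattice models behind this subject ask for a functional model of a larger space. In the theory of Davies, Foda, Jimbo, Miwa and Nakayashiki \cite{DFJMN}, \cite{JM}, the states of the infinite XXZ antiferromagnet form the space $\cH\otimes\cH^*$, where $\cH$ is the sum of the level one modules. The type II vertex operators, which we call spinon operators, create eigenvectors of the transfer matrix from the vacuum. These eigenvectors were conjectured to be complete. The conjecture was extended to the chain of spin $k/2$ in \cite{IIJMNT}, in agreement with Reshetikhin's Bethe ansatz analysis \cite{Re}. If $\cH_0,\dots,\cH_k$ are the modules of level $k$, it reads
\begin{equation}\label{conj}
\cH_a\,\widehat\otimes\,\cH_b^*\ \simeq\ \bigoplus_{n\ge0}\ \int^{\oplus}
V_{\zeta_1}\otimes\cdots\otimes V_{\zeta_n}\otimes\nc^{\cP_n(a,b)} .
\end{equation}
Here $V_\zeta$ is the two-dimensional module, and the integral is over unordered $n$-tuples of points $\zeta_j^2$ on the unit circle. The set $\cP_n(a,b)$ consists of the $n$-step paths from $a$ to $b$ in $\{0,\dots,k\}$. The form factor expansions of the theory rest on \eqref{conj}.

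The crystal version of \eqref{conj}, at $q=0$, is known \cite{DFJMN}, \cite{NY}. The algebraic tensor product also has a filtration by extremal weight modules \cite{BN}. At level one, a functional model for this filtration was built in \cite{FJKMMT}. These results do not give the inner product. They also leave open whether, for real $q$, part of the Hilbert space is orthogonal to all the particle states. We know of no earlier proof of \eqref{conj}, even for $k=1$.

Our main results are Theorems \ref{main} and \ref{transfer}. The first proves \eqref{conj} for every $k\ge1$ and every $0<q<1$, with an explicit Plancherel formula. The second gives the spectral resolution of the transfer matrix for $k=1$.

As in \cite{DM}, we write the correlation functions in a form which displays their zeros and poles. The part played there by the Drinfeld comultiplication is played here by the universal $R$-matrix. It expresses the $n$-point function of spinon operators through one of type I operators, and these operators are bounded. The same formula contains a factor $q^{n^2/4}$, which makes the sum over the number of particles converge. Knowing the poles, we show that a mode of a spinon operator acts on correlation functions as an annihilation operator plus a creation operator. The Plancherel formula then follows from Schur's lemma.

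The two-point functions and exchange relations we need are known \cite{FR}, \cite{IIJMNT}. We derive them again because their normalization matters. Moving a contour across annihilation poles is Smirnov's method of proving locality \cite{Sm}. Fields of the form annihilation plus creation on a Zamolodchikov--Faddeev Fock space come from the work of Schroer \cite{Sc} and Lechner \cite{Le} in quantum field theory.

\section{}

We fix a real number $0<q<1$ and an integer $k\ge1$, and put
$$p=q^{2k+4},\qquad (x;p)_n=\prod_{j=0}^{n-1}(1-xp^j),\qquad \theta(x)=(x;p)_\infty(p/x;p)_\infty .$$
The references \cite{DFJMN}, \cite{JM} take $q$ negative, which changes only signs. Inner products are antilinear in the first argument. The unit circle $\nt$ carries its Haar probability measure.

\begin{defn}
The algebra $U=\Uq$ has generators $E_i,F_i,K_i^{\pm1}$, $i=0,1$. The $K_i$ commute, the $E_i$ and the $F_i$ satisfy the $q$-Serre relations, and
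$$K_iE_jK_i^{-1}=q^{\pm1}E_j,\quad K_iF_jK_i^{-1}=q^{\mp1}F_j,\quad
[E_i,F_j]=\delta_{ij}\frac{K_i^2-K_i^{-2}}{q-q^{-1}},$$
with the upper sign for $i=j$ and the lower sign otherwise. The coproduct is
$$\Delta(K_i)=K_i\otimes K_i,\qquad \Delta(J)=J\otimes K_i^{-1}+K_i\otimes J\quad (J=E_i,F_i).$$
The involution is $E_i^*=F_i$, $K_i^*=K_i$.
\end{defn}

An integer $a$ with $0\le a\le k$ is called a \emph{height}. Put $a^{(0)}=k-a$ and $a^{(1)}=a$. Let $\cH_a$ be the irreducible module with highest weight $\lambda_a=a^{(0)}\Lambda_0+a^{(1)}\Lambda_1$, on which $K_i=q^{h_i/2}$. It has a positive definite inner product compatible with $*$, and we fix a highest weight vector $|a\ra$ of norm one. Let $D$ be the principal degree, so that $D|a\ra=0$ and each $F_i$ raises $D$ by one. We set
$$\cH=\bigoplus_{a=0}^k\cH_a,\qquad \chi_a=\tr_{\cH_a}q^{2D}<\infty .$$

Let $M_{ab}$ be the span of the operators $|u\ra\la u'|$ with $u\in\cH_a$ and $u'\in\cH_b$, and let $M=\bigoplus M_{ab}$. We make $U$ act on $M$ by
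\begin{equation}\label{action}
J\cdot X=JXK_i-K_iXJ\quad(J=E_i,F_i),\qquad K_i\cdot X=K_iXK_i^{-1}.
\end{equation}
Then $M_{ab}=\cH_a\otimes\cH_b^*$ is the tensor product of a highest and a lowest weight module, so it is generated by $|a\ra\la b|$. The functional $X\mapsto\tr(q^DX)$ is invariant, and the inner product $\tr(X^*Y)$ is compatible with $*$. The \emph{space of states} is the completion $\cM$ of $M$. It consists of the Hilbert--Schmidt operators on the completion of $\cH$.

Let $V=\nc v_+\oplus\nc v_-$, with $v_\pm$ orthonormal. The module $V_\zeta$ is $V$ with
$$E_1v_-=\zeta v_+,\quad F_1v_+=\zeta^{-1}v_-,\quad E_0v_+=\zeta v_-,\quad F_0v_-=\zeta^{-1}v_+,$$
and $K_1v_\pm=K_0^{-1}v_\pm=q^{\pm1/2}v_\pm$. It is unitary for $\zeta\in\nt$. The module $V_{\zeta_1}\otimes\cdots\otimes V_{\zeta_n}$ is irreducible when no ratio $\zeta_j^2/\zeta_l^2$ equals $q^2$ \cite{CP}. In particular it is irreducible on $\nt^n$.

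Let $R(\zeta)$ be the operator on $V\otimes V$ which fixes $v_+\otimes v_+$ and $v_-\otimes v_-$, and multiplies $v_+\otimes v_-\pm v_-\otimes v_+$ by $(q\pm\zeta)/(1\pm q\zeta)$. We have $R(\zeta)^{-1}=R(\zeta^{-1})$, and $R(\zeta)$ is unitary for $\zeta\in\nt$. Let $\check R$ be $R$ followed by the flip. Then $\check R(\zeta_1/\zeta_2)$ intertwines $V_{\zeta_1}\otimes V_{\zeta_2}$ with $V_{\zeta_2}\otimes V_{\zeta_1}$, and it satisfies the Yang--Baxter equation.

We use the universal $R$-matrix $\cR$ of $U$ with $D$ adjoined; see \cite{FR}, \cite{JM}. It satisfies $\cR\Delta=\Delta^{\rm op}\cR$ and $(1\otimes\Delta)\cR=\cR_{13}\cR_{12}$. On vectors of weights $\mu,\nu$ it acts by $q^{-(\mu,\nu)}$, plus terms which raise the first weight and lower the second. On $V_{\zeta_1}\otimes V_{\zeta_2}$ it acts by $q^{-1/2}\rho(\zeta^2)R(\zeta)$, where $\zeta=\zeta_1/\zeta_2$ and
\begin{equation}\label{rho}
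\rho(x)=\frac{(q^2x;q^4)_\infty^2}{(x;q^4)_\infty(q^4x;q^4)_\infty}
=\exp\sum_{m\ge1}\frac{1-q^{2m}}{1+q^{2m}}\,\frac{x^m}{m}.
\end{equation}

We next recall the vertex operators \cite{FR}, \cite{DJO}. For heights $a,c$ with $|a-c|=1$, there is a unique formal series
$$\psi_a^c(\zeta)=\sum_{\ep=\pm}v_\ep\otimes\psi^c_{a,\ep}(\zeta):\ \cH_a\to V_\zeta\otimes\cH_c$$
with the following properties. Its coefficient of $\zeta^m$ raises $D$ by $m$, we have $\psi J=\Delta(J)\psi$ for $J\in U$, and $\la c|\psi_a^c(\zeta)|a\ra=v_{a-c}$. This is the spinon operator. The type I operator $\varphi_a^c(\zeta)$ is defined in the same way with $\Delta^{\rm op}$ in place of $\Delta$. We omit the heights when they are clear.

On $\cH_a$ we have $D\equiv(h_1-a)/2$ modulo $2$. Hence
\begin{equation}\label{parity}
\psi^c_{a,\ep}(-\zeta)=\ep\,(a-c)\,\psi^c_{a,\ep}(\zeta).
\end{equation}
Taking adjoints in the intertwining relations, with $\zeta^*=\zeta^{-1}$, and using uniqueness, we get
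\begin{equation}\label{crossing}
\psi^c_{a,\ep}(\zeta)^*=\psi^a_{c,-\ep}(-q\zeta),\qquad
\varphi^c_{a,\ep}(\zeta)^*=\varphi^a_{c,-\ep}(-q^{-1}\zeta).
\end{equation}

The intertwining relations let us move $F_i$ to the left and $E_i$ to the right through any product of vertex operators. So each matrix element of such a product is obtained from the highest one by applying a matrix of Laurent polynomials in the spectral parameters. We call this \emph{reduction to the highest matrix element}.

Let $\cP_n$ be the set of sequences of heights $\ba=(a_0,\dots,a_n)$ with $|a_j-a_{j-1}|=1$. For $\ba\in\cP_n$ put
$$C_\ba=\la a_n|\psi_{a_{n-1}}^{a_n}(\zeta_n)\cdots\psi_{a_0}^{a_1}(\zeta_1)|a_0\ra .$$
It takes values in $V^{\otimes n}$, where the $j$-th factor belongs to $\zeta_j$. Define $C^I_\ba$ in the same way with $\varphi$. Both are power series in the ratios $\zeta_j/\zeta_{j+1}$, with constant term $v_{a_0-a_1}\otimes\cdots\otimes v_{a_{n-1}-a_n}$.

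\begin{lemma}\label{factor}
For a suitable order of the factors in the second product,
$$C_\ba=q^{(n^2-(a_0-a_n)^2)/4}\prod_{j<l}\rho(\zeta_j^2/\zeta_l^2)^{-1}
\prod_{j<l}R_{jl}(\zeta_j/\zeta_l)^{-1}\ C^I_\ba .$$
\end{lemma}

To prove this, let $D$ act on $V[\zeta^{\pm1}]$ as $-\zeta\,d/d\zeta$, so that $\psi$ preserves affine weights. The series $\cR\psi$ intertwines $\Delta^{\rm op}$ and has a nonzero highest matrix element. So it is a nonzero multiple of $\varphi$. Label the copies of $V$ by $1,\dots,n$ and the module $\cH$ by $\infty$. For $j<l$, the formula for $(1\otimes\Delta)\cR$ gives $\psi(\zeta_l)\cR_{j\infty}=\cR_{j\infty}\cR_{jl}\psi(\zeta_l)$. Therefore, up to a constant,
$$\varphi(\zeta_n)\cdots\varphi(\zeta_1)=\cR_{n\infty}\cdots\cR_{1\infty}
\Big(\prod_{j<l}\cR_{jl}\Big)\psi(\zeta_n)\cdots\psi(\zeta_1).$$

Against $\la a_n|$, only the Cartan parts of the $\cR_{j\infty}$ survive. Together they give a constant, because the total weight is fixed. So $C^I_\ba$ is a constant multiple of $\prod\rho\prod R_{jl}\,C_\ba$. We find the constant from the constant terms. With $\ep_j=a_{j-1}-a_j$, the operator $R_{jl}(0)$ acts on these terms by $q^{(1-\ep_j\ep_l)/2}$, and
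$$\sum_{j<l}\frac{1-\ep_j\ep_l}{2}=\frac{n^2-(a_0-a_n)^2}{4}.$$
This proves the lemma. \qed

\medskip
We now compute the two-point functions. Put
$$\omega(x)=\prod_{r\ge0}\rho(p^rx)^{-1},\qquad t_{a,a+1}=q^{2a+2},\qquad t_{a,a-1}=pq^{-2a-2},$$
and write ${}_2\phi_1(A,B;C;y)=\sum_{m\ge0}\frac{(A;p)_m(B;p)_m}{(C;p)_m(p;p)_m}y^m$.

\begin{lemma}\label{two}
Let $\zeta=\zeta_1/\zeta_2$, $x=\zeta^2$, $\ep=a-c$ and $t=t_{ac}$. If $b=a-2\ep$, then $C_{(a,c,b)}=\omega(x)\,v_\ep\otimes v_\ep$. If $b=a$, then
\begin{align*}
C_{(a,c,a)}&=\omega(x)\big(f_1(x)\,v_\ep\otimes v_{-\ep}+\zeta f_2(x)\,v_{-\ep}\otimes v_\ep\big),\\
f_1(x)&={}_2\phi_1(q^2,q^2t;t;q^{-2}x),\\
f_2(x)&=\frac{q-q^{-1}}{1-t}\,{}_2\phi_1(q^2p,q^2t;pt;q^{-2}x).
\end{align*}
In both cases $C^I_{(a,c,b)}$ converges for $|x|<q^2/p$.
\end{lemma}

Indeed, the intertwining relations give
$$(1\otimes E_i)\psi|a\ra=-q^{-1-a^{(i)}/2}(E_i\otimes1)\psi|a\ra,\qquad
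\la b|\psi F_i=q^{-b^{(i)}/2}F_i\la b|\psi .$$
The same formulas hold for $\varphi$ with $q^{-1}$ in place of $q$. So for $u\in\cH_c$ of weight $\lambda_c-n_0\alpha_0-n_1\alpha_1$ we have
\begin{equation}\label{rescale}
\la u|\varphi|a\ra=\prod_iq^{n_i(a^{(i)}+2)}\la u|\psi|a\ra,\qquad
\la b|\varphi|u\ra=\prod_iq^{n_ib^{(i)}}\la b|\psi|u\ra .
\end{equation}
The contribution of $u$ to the two-point function has degree $n_0+n_1$ in $\zeta$.

If $b\ne a$, only $n_0=n_1$ occurs, and \eqref{rescale} gives $C^I(x)=C(px)$. Lemma \ref{factor} then yields $C(x)=\rho(x)^{-1}C(px)$, which is the first case.

If $b=a$, then by weights and parity $C$ has the stated form for some power series $f_1,f_2$ with $f_1(0)=1$. By \eqref{rescale},
$$C^I=\omega(px)\big(f_1(px)\,v_\ep\otimes v_{-\ep}+t\zeta f_2(px)\,v_{-\ep}\otimes v_\ep\big).$$
Lemma \ref{factor} now becomes the $q$-Knizhnik--Zamolodchikov equation
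\begin{equation}\label{qkz}
R(\zeta)\binom{f_1(x)}{\zeta f_2(x)}=q\binom{f_1(px)}{t\zeta f_2(px)},
\end{equation}
that is,
\begin{align*}
(1-q^{-2}x)f_1(x)&=(1-x)f_1(px)+(q-q^{-1})\,tx\,f_2(px),\\
(1-q^{-2}x)f_2(x)&=(q-q^{-1})f_1(px)+(1-x)\,t\,f_2(px).
\end{align*}
These equations determine the coefficients recursively, and the stated series satisfy them. The formulas for $C^I$ give the last assertion. \qed

\begin{lemma}\label{bounded}
The operator $\varphi_a^c(1)$ is a constant multiple of an isometry from $\cH_a$ into the Hilbert completion of $V\otimes\cH_c$.
\end{lemma}

To see this, note that by \eqref{crossing}
$$\sum_\ep\varphi_\ep(1)^*\varphi_\ep(1)=\sum_\ep\varphi_{-\ep}(-q^{-1})\varphi_\ep(1).$$
The right side is a two-point function at $\zeta_1/\zeta_2=-q$. Its matrix elements converge, by Lemma \ref{two} and reduction to the highest matrix element. So $\varphi(1)u$ has finite norm for every $u\in\cH_a$. When $\zeta_1=-q\zeta_2$, the functional $v_\ep\otimes v_{\ep'}\mapsto\delta_{\ep,-\ep'}$ on $V_{\zeta_1}\otimes V_{\zeta_2}$ is invariant for $\Delta^{\rm op}$. Hence the form $\la\varphi(1)u,\varphi(1)u'\ra$ is contravariant. It is therefore a multiple of $\la u,u'\ra$. \qed

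\medskip
We normalize the spinon operators by means of the positive numbers
\begin{equation}\label{g}
g_{ac}=\omega(q^2)\,\frac{(q^2;p)_\infty(q^2t_{ac};p)_\infty}{(p;p)_\infty(t_{ac};p)_\infty},
\qquad \Psi_a^c(\zeta)=g_{ca}^{-1/2}\,\psi_a^c(\zeta).
\end{equation}
For $X\in M$ and $\ba\in\cP_n$, define the correlation function
$$G_\ba[X]=\tr\big(q^D\,\Psi_{a_{n-1}}^{a_n}(\zeta_n)\cdots\Psi_{a_0}^{a_1}(\zeta_1)\,X\big).$$
It depends only on the component of $X$ in $M_{a_0a_n}$. By \eqref{action} and the invariance of $\tr(q^D\,\cdot\,)$, the map $X\mapsto G_\ba[X]$ is $U$-linear, with values in $V_{\zeta_1}\otimes\cdots\otimes V_{\zeta_n}$. We collect these functions into one function $G_n[X]$ with values in $V^{\otimes n}\otimes\nc^{\cP_n}$. Let $\cD_n$ be the region $0<|\zeta_1|\le\cdots\le|\zeta_n|$.

\begin{prop}\label{poles}
Let $X\in M$. The series $G_n[X]$ converges when all $|\zeta_j/\zeta_{j+1}|<q$. Its sum has the form
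$$G_n[X]=\prod_{j<l}\frac{\zeta_l^2-\zeta_j^2}{q^2\zeta_l^2-\zeta_j^2}\cdot h(\zeta_1,\dots,\zeta_n),$$
where $h$ is continuous on $\cD_n$ and holomorphic in its interior. Moreover, there is a constant $\kappa$, depending on $X$ but not on $n$, such that
\begin{equation}\label{gauss}
\|G_n[X]\|\le\kappa\,q^{n^2/5}\qquad\text{on }\nt^n .
\end{equation}
\end{prop}

For the proof, take first $X=|a\ra\la b|$. Then $G_\ba[X]$ is $C_\ba$ times a product of $n$ constants from \eqref{g}. With $y_j=\zeta_j/\zeta_{j+1}$ we have
$$C^I_\ba=\la a_n|\varphi(1)\,y_{n-1}^D\,\varphi(1)\cdots y_1^D\,\varphi(1)|a_0\ra .$$
By Lemma \ref{bounded}, this function is holomorphic for $|y_j|<1$ and continuous for $|y_j|\le1$. It is bounded there by $\kappa_1^n$ for some $\kappa_1$.

On the closed unit disc, $\rho(x)^{-1}$ is $1-x$ times a holomorphic function without zeros. The only poles of $R(\zeta)^{-1}$ are simple ones at $\zeta=\pm q$. So Lemma \ref{factor} gives the stated form of $G_n[X]$.

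On $\nt^n$ the matrices $R_{jl}$ are unitary. Since $|a_0-a_n|\le k$, we get
$$\|C_\ba\|\le\kappa_1^n\,q^{(n^2-k^2)/4}\prod_{j<l}|\rho(x_j/x_l)|^{-1},\qquad x_j=\zeta_j^2 .$$
Fix $\delta>0$. For $x\in\nt$ and $0<r<1$ we have $r|1-x|^2\le|1-rx|^2$. So for $r$ close enough to $1$, the inequality $|\rho(x)|^{-1}\le e^\delta|\rho(rx)|^{-1}$ holds on $\nt$. By \eqref{rho},
$$\sum_{j<l}\log|\rho(rx_j/x_l)|^{-1}
=\frac12\sum_{m\ge1}\frac{1-q^{2m}}{1+q^{2m}}\frac{r^m}{m}\Big(n-\Big|\sum_jx_j^m\Big|^2\Big)
\le\frac n2\log\frac1{1-r}.$$
Thus $\|C_\ba\|\le\kappa_2^n\,e^{\delta n^2}q^{(n^2-k^2)/4}$, with $\kappa_2$ depending on $\delta$. There are at most $2^n$ paths starting from $a$. Taking $\delta$ small, we obtain \eqref{gauss}.

A general $X$ is a finite sum of terms $J\cdot|a\ra\la b|$ with $J\in U$. Each $J$ acts on $V_{\zeta_1}\otimes\cdots\otimes V_{\zeta_n}$ by a matrix of Laurent polynomials. Its norm on $\nt^n$ grows at most exponentially in $n$, so the same bound applies. \qed

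\medskip
To describe the symmetry of $G_n[X]$, we define an operator $W_j(\zeta)$ on $\nc^{\cP_n}$ which changes only the height $a_j$. It is the identity on the paths with $a_{j-1}\ne a_{j+1}$. If $a_{j-1}=a_{j+1}=a$, its entries are indexed by the heights $c,c'$ adjacent to $a$. With $x=\zeta^2$, $t=t_{ac}$ and $c'\neq c$, they are
$$W_{cc}=\zeta^{-1}\frac{\theta(q^2)\,\theta(tx)}{\theta(t)\,\theta(q^2/x)},\qquad
W_{cc'}=q\,\frac{\sqrt{\theta(q^2t)\,\theta(q^{-2}t)}}{\theta(t)}\,\frac{\theta(1/x)}{\theta(q^2/x)} .$$
These are the face weights of Andrews, Baxter and Forrester \cite{ABF}. The matrix $W_j$ is symmetric, because $t_{ac}t_{ac'}=p$. We put
$$S_j(\zeta)=\frac{\omega(\zeta^2)}{\omega(\zeta^{-2})}\,\check R_{j,j+1}(\zeta^{-1})\otimes W_j(\zeta).$$
The scalar factor is analytic and of modulus one on $\nt$.

\begin{prop}\label{exchange}
Let $X\in M$. On the part of $\cD_n$ where $|\zeta_j|=|\zeta_{j+1}|$,
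\begin{equation}\label{exch}
G_n[X](\dots,\zeta_j,\zeta_{j+1},\dots)=S_j(\zeta_j/\zeta_{j+1})\,G_n[X](\dots,\zeta_{j+1},\zeta_j,\dots).
\end{equation}
The residue in the first two variables is given by
\begin{multline}\label{res}
\lim_{\zeta_1\to-q\zeta_2}\Big(1-\frac{\zeta_1^2}{q^2\zeta_2^2}\Big)G_\ba[X]\\
=\delta_{a_0a_2}\sqrt{\frac{g_{a_0a_1}}{g_{a_1a_0}}}\,(v_+\otimes v_-+v_-\otimes v_+)\otimes G_{(a_2,\dots,a_n)}[X].
\end{multline}
\end{prop}

We begin with $n=2$. Both sides of \eqref{exch} are $U$-linear in $X$. The same is true of \eqref{res}, since $v_+\otimes v_-+v_-\otimes v_+$ is invariant in $V_{-q\zeta}\otimes V_\zeta$. So we may take $X=|a\ra\la b|$. If $b\ne a$, both formulas are immediate from Lemma \ref{two}.

Let $b=a$. The coefficients of $(q^{-2}x)^m$ in $f_1$ and $f_2$ tend to $g_{ac}/\omega(q^2)$ and $-q^{-1}g_{ac}/\omega(q^2)$. Together with \eqref{g}, this gives \eqref{res}.

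For \eqref{exch} we use Watson's formula \cite[(4.3.2)]{GR},
\begin{multline*}
{}_2\phi_1(A,B;C;y)=\frac{(B;p)_\infty(C/A;p)_\infty\,\theta(Ay)}{(C;p)_\infty(B/A;p)_\infty\,\theta(y)}\,
{}_2\phi_1\Big(A,\frac{Ap}C;\frac{Ap}B;\frac{Cp}{ABy}\Big)\\+(A\leftrightarrow B).
\end{multline*}
Write $N_c(\zeta)=C_{(a,c,a)}/\omega(x)$. By \eqref{qkz}, the two components of $\check R(\zeta)N_c(\zeta)$ are $qt\zeta f_2(px)$ and $qf_1(px)$. Applying Watson's formula to each of them gives
\begin{gather*}
\check R(\zeta)N_c(\zeta)=W_{cc}\,N_c(\zeta^{-1})+q\,w(t)\frac{\theta(1/x)}{\theta(q^2/x)}\,N_{c'}(\zeta^{-1}),\\
w(t)=\frac{(q^2t;p)_\infty(q^{-2}t;p)_\infty}{(t;p)_\infty^2}.
\end{gather*}
If $a$ is $0$ or $k$, then $t=q^2$ and the second term vanishes. Otherwise put $t'=t_{ac'}=p/t$. The normalization \eqref{g} multiplies $N_c$ by $(g_{ac}g_{ca})^{-1/2}$. From $t_{ca}=q^{-2}t'$ and $t_{c'a}=q^{-2}t$ we find
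$$\frac{g_{ac'}\,g_{c'a}}{g_{ac}\,g_{ca}}=\frac{w(t')}{w(t)}.$$
So the normalization replaces $w(t)$ by $\sqrt{w(t)w(t')}=\sqrt{\theta(q^2t)\theta(q^{-2}t)}/\theta(t)$. This is \eqref{exch} for $n=2$.

For general $n$, take all ratios of consecutive variables small, except the one in question. Expand in the other $n-2$ variables. By cyclicity of the trace, each coefficient is a component of $G_2[X']$ for some $X'\in M$. So the formulas hold in this region. By Proposition \ref{poles} they extend analytically in the remaining ratios, and then by continuity to the boundary of $\cD_n$. \qed

\medskip
Let $\fL_n$ be the Hilbert space of square integrable functions $\nt^n\to V^{\otimes n}\otimes\nc^{\cP_n}$ with the parity prescribed by \eqref{parity}. That is, the component along $v_{\ep_1}\otimes\cdots\otimes v_{\ep_n}\otimes\ba$ is multiplied by $\ep_j(a_{j-1}-a_j)$ under $\zeta_j\mapsto-\zeta_j$. The algebra $U$ acts on $\fL_n$ pointwise, by bounded operators and compatibly with $*$. Define
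$$(s_jf)(\zeta_1,\dots,\zeta_n)=S_j(\zeta_j/\zeta_{j+1})\,f(\dots,\zeta_{j+1},\zeta_j,\dots).$$
These operators commute with $U$. They preserve the parity condition, as one sees from the parity in $\zeta$ of the entries of $\check R$ and $W_j$.

The $s_j$ give a unitary action of the symmetric group. Indeed, the vectors $C_\ba$ with fixed end points have distinct basis vectors as constant terms. So they are linearly independent on a dense subset of $\nt^n$. Thus \eqref{exch} and the corresponding identities for $\check R$ imply $W_j(\zeta)W_j(\zeta^{-1})=1$ and the braid relations. Since $W_j$ is symmetric and $\overline{W_j(\zeta)}=W_j(\zeta^{-1})$ on $\nt$, it is unitary there.

\begin{defn}
The $n$-spinon space $\fF_n\subset\fL_n$ is the subspace fixed by all the $s_j$. The \emph{spinon Fock space} is the Hilbert sum $\fF=\bigoplus_{n\ge0}\fF_n$. The paths of length zero give an orthonormal basis $\Omega_0,\dots,\Omega_k$ of $\fF_0$. The \emph{spinon transform} is the linear map $X\mapsto\hat X=(\hat X_n)_{n\ge0}$ on $M$ given by
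$$\hat X_n=(n!\,\chi_b)^{-1/2}\,G_n[X]\big|_{\nt^n}\qquad(X\in M_{ab}).$$
\end{defn}

By Propositions \ref{poles} and \ref{exchange}, $\hat X$ lies in $\fF$, and $\|\hat X_n\|$ decays faster than any exponential. The transform is $U$-linear. Restricting functions to a fundamental domain identifies the part of $\fF$ with end points $a,b$ with the right side of \eqref{conj}.

A \emph{mode} is a triple $\eta=(a,c,m)$ with $a,c$ adjacent heights and $m\in\nz$. Its spin is $\ep=(-1)^m(a-c)$. Let $\Psi_\eta$ be the coefficient of $\zeta^m$ in $\Psi_{a,\ep}^c(\zeta)$, extended by zero to the other summands of $\cH$. By \eqref{parity}, these are all the nonzero coefficients. Put
$$\bar\eta=(c,a,-m),\qquad\gamma_\eta=(-q)^{-m}\sqrt{g_{ac}/g_{ca}} .$$
Then $\gamma_\eta\gamma_{\bar\eta}=1$, and \eqref{crossing} gives $\Psi_\eta^*=\gamma_\eta\Psi_{\bar\eta}$.

For $f\in\fF_{n-1}$, let $\eta\otimes f\in\fL_n$ be supported on the paths $(a,c,\dots)$, with components
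$$\zeta_1^m\,v_\ep\otimes f_{(c,\dots)}(\zeta_2,\dots,\zeta_n).$$
Let $\Pi_n$ be the orthogonal projection of $\fL_n$ onto $\fF_n$. The creation operator is $Z_\eta^*f=\sqrt n\,\Pi_n(\eta\otimes f)$. Its adjoint $Z_\eta$ takes $\sqrt n$ times the corresponding Fourier coefficient in the first variable. Both have norm at most $\sqrt n$ between $\fF_{n-1}$ and $\fF_n$. A vector of $\fF_n$ with $n\ge1$ which is killed by all the $Z_\eta$ is zero. We put
$$\hat\Psi_\eta=Z_\eta+\gamma_\eta Z^*_{\bar\eta}.$$
On rapidly decreasing sequences we have $\hat\Psi_\eta^*=\gamma_\eta\hat\Psi_{\bar\eta}$, just as for $\Psi_\eta$.

\begin{prop}\label{field}
For every $X\in M$ and every mode $\eta$, we have $\widehat{\Psi_\eta X}=\hat\Psi_\eta\hat X$.
\end{prop}

To prove it, let $\eta=(a,c,m)$ have spin $\ep$. Fix a point of $\nt^n$ with distinct $\zeta_j^2$. Let $h(w)$ be the component of $G_{n+1}[X](w,\zeta_1,\dots,\zeta_n)$ with first spin $\ep$ and first step $(a,c)$. Then $G_n[\Psi_\eta X]$ is the integral of $w^{-m}h(w)\,dw/(2\pi iw)$ over a small circle. This holds for the power series, and it extends to $\cD_n$ by Proposition \ref{poles}.

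We move the contour to $|w|=1$. After normalization, the integral over this circle gives $Z_\eta\hat X_{n+1}$. By Proposition \ref{poles}, the only poles crossed are simple ones at $w=\pm q\zeta_j$. The two poles attached to $\zeta_j$ contribute equally, because $w^{-m}h(w)$ is even.

By \eqref{res}, the two poles attached to $\zeta_1$ together contribute
$$\gamma_\eta\ \bar\eta\otimes G_{n-1}[X].$$
By \eqref{exch}, $h(w)$ is fixed by $s_1,\dots,s_{n-1}$ acting on the variables $\zeta_1,\dots,\zeta_n$. So the poles attached to $\zeta_j$ contribute $s_{j-1}\cdots s_1$ applied to this vector. The vector is fixed by $s_2,\dots,s_{n-1}$, so the sum over $j$ is $n\gamma_\eta\Pi_n(\bar\eta\otimes G_{n-1}[X])$. Dividing by $\sqrt{n!\chi_b}$, we get $\gamma_\eta Z^*_{\bar\eta}\hat X_{n-1}$. \qed

\begin{lemma}\label{schur}
Let $\beta$ be a sesquilinear form on $\cH$ for which distinct $\cH_a$ are orthogonal. Suppose that $\beta(\Psi_\eta u,u')=\beta(u,\Psi_\eta^*u')$ for all $\eta$. Then $\beta$ is a multiple of the inner product.
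\end{lemma}

We first show that the $\Psi_\eta$ generate $\cH$ from $|0\ra$. Let $\cH'$ be the subspace they generate. The modes with $m=0$ show that it contains every $|c\ra$.

Suppose $F_1|c\ra\ne0$, so that $c\ge1$. The vector $u=\Psi_{(c-1,c,1)}|c-1\ra$ has the weight and degree of $F_1|c\ra$, so it is a multiple of that vector. By the first formula in the proof of Lemma \ref{two}, $E_1u\ne0$. Hence $F_1|c\ra\in\cH'$, and in the same way $F_0|c\ra\in\cH'$. The intertwining relation writes $F_i\Psi_\eta$ as a combination of $\Psi_\eta F_i$ and $K_i^{-1}\Psi_{\eta'}$ for a mode $\eta'$. It follows that $\cH'$ is stable under the $F_i$, and so $\cH'=\cH$.

The eigenspaces of $D$ have finite dimension. So we can write $\beta(u,u')=\sum_{r\in\nz}\la u,B_ru'\ra$, where $B_r$ preserves each $\cH_a$ and raises $D$ by $r$. The operators $B_r$ and $B_r^*$ commute with all the $\Psi_\eta$. If $r\ne0$, one of them lowers the degree, so it kills $|0\ra$ and vanishes. Finally, $B_0$ acts on $|0\ra$ by a scalar, so it is that scalar. \qed

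\medskip
We come to the main theorem.

\begin{thm}\label{main}
For every $k\ge1$ and every $0<q<1$, the spinon transform extends to a unitary operator $\cU$ from $\cM$ onto $\fF$. Hence \eqref{conj} holds. For $X,Y\in M_{ab}$,
\begin{equation}\label{planch}
\tr(X^*Y)=\frac1{\chi_b}\sum_{n\ge0}\frac1{n!}\sum_{\ba\in\cP_n(a,b)}\int_{\nt^n}\big\la G_\ba[X],G_\ba[Y]\big\ra .
\end{equation}
\end{thm}

Consider the form $B(X,Y)=\la\hat X,\hat Y\ra$ on $M$. It is finite by \eqref{gauss}, and distinct $M_{ab}$ are orthogonal for it. By Proposition \ref{field},
$$B(\Psi_\eta X,Y)=B(X,\Psi_\eta^*Y).$$
So Lemma \ref{schur} gives
$$B\big(|u\ra\la u'|,\ |v\ra\la v'|\big)=\la u,v\ra\,B'\big(\la u'|,\la v'|\big)$$
for some form $B'$ on $\cH^*$.

The form $B$ is compatible with the action \eqref{action} and with $*$. The condition for $K_i$ shows that different weights are orthogonal for $B'$. In the conditions for $E_i$ and $F_i$, the terms acting on the left cancel. What remains says that $B'$ is contravariant. So on $\cH_b^*$ the form $B'$ is a constant $\kappa_b$ times the standard one. We have $\kappa_b>0$, because the transform of $|b\ra\la b|$ has the nonzero component $\chi_b^{-1/2}\Omega_b$.

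Thus the transform extends to a bounded operator $\cU:\cM\to\fF$. On the closure of $\cH\otimes\cH_b^*$ it is $\sqrt{\kappa_b}$ times an isometry. Its range is closed. Let $Q$ be the orthogonal projection onto the range.

We claim that $Q$ preserves each $\fF_n$. Let $U_i$ be the subalgebra generated by $E_i,F_i,K_i^{\pm1}$. Both $\cM$ and $\fF$ are Hilbert sums of finite-dimensional simple $U_i$-modules. For $J\in U_i$, let $J^{[N]}$ act as $J$ on the summands of dimension at most $N$, and as zero on the others. These operators are bounded, they form a family closed under adjoints, and $\cU$ intertwines them. So $Q$ commutes with them. On $\fF_n$ we have $J^{[N]}=J$ as soon as $N>n$. Hence every block $Q_{nn'}:\fF_{n'}\to\fF_n$ of $Q$ commutes with $U$.

The vectors of $h_1$-weight $n'$ generate a dense submodule of $\fF_{n'}$. Indeed, suppose that $f$ is orthogonal to this submodule. Then for all $J\in U$ the vector $Jf$ has no component along $v_+^{\otimes n'}$. Since $U$ has countable dimension and $V_{\zeta_1}\otimes\cdots\otimes V_{\zeta_{n'}}$ is irreducible, $f$ vanishes almost everywhere. If $n<n'$, the weight $n'$ does not occur in $\fF_n$, so $Q_{nn'}=0$. Taking adjoints, we get $Q_{nn'}=0$ for $n>n'$ as well. This proves the claim.

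Next we show by induction on $n$ that $\ker Q\cap\fF_n=0$. For $n=0$ this follows from the components $\chi_b^{-1/2}\Omega_b$ found above. Let $n\ge1$ and $f\in\ker Q\cap\fF_n$. For every $X\in M$, Proposition \ref{field} gives
$$\la\hat\Psi_\eta f,\hat X\ra=\la f,\widehat{\Psi_\eta^*X}\ra=0 .$$
So $\hat\Psi_\eta f\in\ker Q$. By the claim, its component $Z_\eta f\in\fF_{n-1}$ also lies in $\ker Q$, and hence is zero. This holds for all $\eta$, so $f=0$. Therefore $\cU$ is onto.

It remains to find $\kappa_b$. By the definition of $\hat X_0$,
$$\cU^*\Omega_b=\chi_b^{-1/2}\,q^D|_{\cH_b},$$
and this is a unit vector of $\cM$. On the other hand, since $\cU$ is onto, $\cU\cU^*\Omega_b=\kappa_b\Omega_b$. So $\kappa_b=1$, and the theorem is proved. \qed

\medskip
By Proposition \ref{field} and duality, we have
\begin{equation}\label{states}
\cU^*\big(\hat\Psi_{\eta_r}\cdots\hat\Psi_{\eta_1}\Omega_b\big)=\chi_b^{-1/2}\,\Psi_{\eta_r}\cdots\Psi_{\eta_1}\,q^D|_{\cH_b}.
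\end{equation}
So the operators on the right are Hilbert--Schmidt. They span a dense subspace of $\cM$, because $\hat\Psi_\eta$ is a nonzero multiple of a creation operator plus a term which lowers the number of particles. This is completeness in the sense of \cite{DFJMN}: the spinon operators create all states from the vacua $q^D|_{\cH_b}$.

We note two further consequences. For bounded operators $A,A'$ on $\cH$, Parseval's identity for $Aq^D$ and $A'q^D$ expands $\tr(q^{2D}A^*A')$ over intermediate spinon states, and this series converges absolutely. Also, $u\mapsto\cU(|u\ra\la0|)$ is a functional model of each integrable module $\cH_a$, in which \eqref{planch} is an integral formula for the inner product.

From now on $k=1$. Then $t=q^2$ and $p=q^6$, and the $q$-binomial theorem turns Lemma \ref{two} into
\begin{equation}\label{one}
C_{(a,c,a)}=f(x)\big(v_\ep\otimes v_{-\ep}-q^{-1}\zeta\,v_{-\ep}\otimes v_\ep\big),\qquad
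f(x)=\frac{(x;q^4)_\infty}{(q^{-2}x;q^4)_\infty}.
\end{equation}
As a check on \eqref{planch}, take $X=Y=|0\ra\la0|$. The terms $n=0$ and $n=2$ of the sum give $1+q^2+q^4+2q^6+O(q^8)$. This agrees with $\chi_0=1/(q^2;q^4)_\infty$.

Let $\Phi_\ep(\xi)$ be the positive multiple of $\varphi^1_{0,\ep}(\xi)+\varphi^0_{1,\ep}(\xi)$ for which $\sum_\ep\Phi_\ep^*\Phi_\ep=1$ on $\xi\in\nt$. It exists by Lemma \ref{bounded} and the symmetry of the Dynkin diagram. The transfer matrix of \cite{DFJMN}, \cite{JM}, written for positive $q$, is the bounded operator on $\cM$ given by
$$T(\xi)X=\sum_\ep\Phi_\ep(\xi)\,X\,\Phi_{-\ep}(-\xi),\qquad\xi\in\nt .$$
Its expected eigenvalues are built from
$$\tau(\zeta)=\zeta\,\frac{(q\zeta^{-2};q^4)_\infty(q^3\zeta^2;q^4)_\infty}{(q\zeta^2;q^4)_\infty(q^3\zeta^{-2};q^4)_\infty}.$$
This function is odd, holomorphic for $q^3<|\zeta|^2<q^{-1}$, and of modulus one on $\nt$. It satisfies $\tau(-q\zeta)\tau(\zeta)=1$.

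\begin{thm}\label{transfer}
Let $k=1$. The operator $\cU\,T(\xi)\,\cU^*$ replaces every height $a$ by $1-a$, and multiplies $\fF_n$ by $\prod_{j=1}^n\tau(\zeta_j/\xi)$.
\end{thm}

Let $\Gamma$ be the unitary operator on $\fF$ just described. We shall show that $T(\xi)$ and $\cU^*\Gamma\cU$ satisfy the same commutation relation with the modes.

Put $x=\zeta^2/\xi^2$ and $\mathbf v=v_+\otimes v_--q^{-1}(\zeta/\xi)\,v_-\otimes v_+$, where the first factor belongs to $\psi$. From \eqref{rescale} and \eqref{one} we get
$$\la1|\varphi(\xi)\psi(\zeta)|1\ra=f(qx)\,\mathbf v,\qquad
\la1|\psi(\zeta)\varphi(\xi)|1\ra=-q\,(\xi/\zeta)\,f(q^5/x)\,\mathbf v .$$
Both series converge for $q^3<|x|<q$, and the ratio of the second to the first is $\tau(\zeta/\xi)$. The same holds for $|0\ra$ by symmetry. By reduction to the highest matrix element,
$$\Psi(\zeta)\Phi(\xi)=\tau(\zeta/\xi)\,\Phi(\xi)\Psi(\zeta)$$
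holds for all matrix elements in this annulus. This is the commutation relation of \cite{JM}.

For $k=1$ a mode is determined by its spin $\ep$ and by $m$, and $\gamma_\eta=(-q)^{-m}$. Write $\tau(\zeta/\xi)=\sum_l\tau_l\zeta^l$, so that $\sum_l|\tau_l|(1+q^l)<\infty$. For $X\in M$ put
$$X'=\sum_l\tau_l\,\Psi_{\ep,m-l}X .$$
By Theorem \ref{main} and Proposition \ref{field}, $\|\Psi_{\ep,m-l}X\|=O(1+q^l)$. So this series converges in $\cM$. The commutation relation gives
\begin{equation}\label{comm}
\la\Psi_{\ep,m}^*Y,\,T(\xi)X\ra=\la Y,\,T(\xi)X'\ra\qquad(X,Y\in M).
\end{equation}

On the Fock space we have
$$\hat\Psi_{\ep,m}\Gamma=\Gamma\sum_l\tau_l\hat\Psi_{\ep,m-l}.$$
For the annihilation parts this is clear. For the creation parts it follows from $\tau(-q\zeta)=\tau(\zeta)^{-1}$. So \eqref{comm} also holds for $\cU^*\Gamma\cU$, and hence for the difference $L=T(\xi)-\cU^*\Gamma\cU$.

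By \eqref{crossing}, $q^D\Phi_{-\ep}(-\xi)^*=\Phi_\ep(\xi)q^D$. So $T(\xi)^*$ exchanges the two vacua $q^D|_{\cH_b}$. The operator $\cU^*\Gamma^*\cU$ does the same, so $L^*$ kills both vacua.

Let $Y$ be one of the operators \eqref{states}, and suppose that $L^*Y=0$. The restrictions $Y_N$ of $Y$ to the degrees at most $N$ lie in $M$. In $\cM$ we have $Y_N\to Y$ and $\Psi^*_{\ep,m}Y_N\to\Psi^*_{\ep,m}Y$. So \eqref{comm} for $L$ gives
$$\la\Psi_{\ep,m}^*Y,LX\ra=\la Y,LX'\ra=0\qquad(X\in M).$$
By induction, $L^*$ kills all the operators \eqref{states}. Their span is dense, so $L=0$. \qed

\medskip
In particular $T(\xi)$ is unitary. The XXZ Hamiltonian of \cite{DFJMN} is a positive multiple of $-\xi\,T(\xi)^{-1}dT(\xi)/d\xi$ at $\xi=1$. By Theorem \ref{transfer}, this operator acts on $\fF_n$ as multiplication by
$$\varepsilon(\zeta_1)+\cdots+\varepsilon(\zeta_n),\qquad
\varepsilon(\zeta)=\sum_{m\in\nz}\frac{2\zeta^{2m}}{q^m+q^{-m}} .$$
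The function $\varepsilon$ is analytic and not constant on $\nt$, and it is positive by Poisson summation. So the Hamiltonian has exactly two ground states. The rest of its spectrum is purely absolutely continuous, and it is the union of the intervals $[n\min\varepsilon,\ n\max\varepsilon]$ for $n\ge1$.

Two questions remain outside this paper. We have taken $\cM$ and $T(\xi)$ as the definition of the infinite chain, as in \cite{JM}, and we have not studied the limit of finite chains. We have also treated only $\Uq$. For $U_q(\widehat{\mathfrak{sl}}(n))$, the contour in Proposition \ref{field} also crosses poles at which two particles fuse into a third. We expect that their residues cancel in pairs in the form $B$, and that the same Plancherel formula holds with all the fundamental modules as particles.

\end{document}
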